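\documentclass[11pt]{article}
\usepackage{amsmath,amssymb,amsthm}

\newtheorem{theo}{Theorem}[section]
\newtheorem{prop}[theo]{Proposition}
\newtheorem{lemma}[theo]{Lemma}

\newcommand{\C}{\mathbb C}
\newcommand{\R}{\mathbb R}
\newcommand{\Z}{\mathbb Z}
\newcommand{\g}{\mathfrak g}
\newcommand{\m}{\mathfrak m}
\newcommand{\cO}{\mathcal O}
\newcommand{\Sym}{\operatorname{Sym}}
\newcommand{\tr}{\operatorname{tr}}
\newcommand{\fp}{\mathop{\mathrm{f.p.}}_{t=0}}
\newcommand{\RR}{\mathit{RR}}
\newcommand{\Td}{\mathit{Td}}
\newcommand{\Ch}{\mathit{Ch}}

\title{A Riemann-Roch Formula for Multiplicities\\ at Singular Values}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
For a Hamiltonian action of a compact connected Lie group on a prequantized
compact symplectic manifold, the multiplicity of a weight $\mu$ is given by
Kawasaki's formula on the reduced space, provided that $\mu$ is a regular
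value of the moment map. We remove this assumption. The multiplicity becomes
a sum over the strata of the singular reduced space. Each stratum contributes
a Kawasaki integral, formed with its own symplectic form and its logarithmic
Todd class, and weighted by the finite part of the Molien series of its normal
cone. Each contribution is a rational symplectic invariant. The formula holds
for all powers of the line bundle and needs no K\"ahler structure. It also
gives all multiplicities in an open cone around the ray through $\mu$, on all
sides of the walls that meet there. An example shows that the Todd form of the
reduced metric cannot replace the logarithmic Todd class in this generality.
\end{abstract}

\section{Introduction}

Let $(M,\omega)$ be a compact symplectic manifold on which a compact connected
Lie group $G$ acts with equivariant moment map $J:M\to\g^*$, and let $L\to M$
be an equivariant prequantum line bundle. An invariant compatible almost
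complex structure determines a Dirac operator on $M$. Its index with
coefficients in an equivariant complex vector bundle $E$ is a virtual
representation $\RR(M,E)$ of $G$. Write $\Lambda_+$ for the set of dominant
weights and $V_\nu$ for the irreducible representation with highest weight
$\nu$. We study the multiplicities in
\begin{equation}
\RR(M,L^m)=\sum_{\nu\in\Lambda_+}N^{(m)}(\nu)\,V_\nu,\qquad m\ge 1.
\end{equation}

Guillemin and Sternberg \cite{GS82} discovered that these numbers are governed
by the reduced spaces $M_\mu=J^{-1}(\mu)/G_\mu$. At a regular value, $M_\mu$
is an orbifold. The relation then takes the form of Kawasaki's Riemann-Roch
Formula \cite{K79,K81}, an integral over the inertia orbifold $\Sigma_\mu$ of
$M_\mu$. (The notation is recalled in Section \ref{statement}.)

\begin{theo}[E. Meinrenken \cite{M96,M98}]\label{regular}
If $\mu\in\Lambda_+$ is a regular value of $J$, then for all $m\ge1$,
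\begin{equation}\label{old}
N^{(m)}(m\mu)=\int_{\Sigma_\mu}\frac1{d_\Sigma}\,
\frac{\Td(\Sigma_\mu)\,\Ch^\Sigma(L_\mu^m)}{D^\Sigma(N_\Sigma)}.
\end{equation}
\end{theo}

This is the main theorem of \cite{M96}. It is proved there for large $m$, and
for all $m$ if $J(M)$ consists of regular elements of $\g^*$. The abelian case
was found independently by Vergne \cite{V96}. The restriction on $m$ was
lifted in \cite{M98}, and other proofs were given by Tian-Zhang \cite{TZ98}
and Paradan \cite{P01}.

The remaining hypothesis fails in basic examples, such as the
$SU(2)$-invariants of an even number of equal spins. The space $M_\mu$ is then
only a stratified symplectic space \cite{SL91}. Meinrenken and Sjamaar
\cite{MS99} proved that $N^{(m)}(m\mu)$ is the Riemann-Roch number of a
desingularization of $M_\mu$, which may be Kirwan's \cite{Ki85} or a nearby
reduced space. In the holomorphic setting, Sjamaar \cite{S95} and Teleman
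\cite{T00} identified the invariant sections and the invariant cohomology with
those of the singular quotient. These results do not say what becomes of the
right hand side of (\ref{old}) on $M_\mu$ itself, or what each singular
stratum contributes. This question goes back to \cite{S95}. Delarue, Ioos and
Ramacher \cite{DIR} answered it for circle actions that are free on the level
set away from the fixed points, by a formula in which every term is a
symplectic invariant. They left other groups for future work.

Here we give such a formula for all $G$, all $\mu$ and all $m\ge1$, with no
assumption on the stabilizers. The weight attached to a stratum is given in
closed form, as the finite part of a Molien-Weyl integral over the stabilizer.
Our formula also admits vector bundle coefficients on which the stabilizers
act nontrivially. For that reason it computes $N^{(m)}(\nu)$ for all $\nu$
with $\nu/m$ in a fixed neighborhood of $\mu$. The Riemann-Roch numbers of
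Kirwan's desingularization do not have this property.

The proof starts from Witten's deformation of the Dirac symbol, in the
$K$-theoretic form developed by Paradan and Vergne \cite{V96,P01,PV19}. This
localizes the multiplicity near the level set. We remove the strata one at a
time by the symplectic blow-ups of \cite{Ki85,MS99}. To measure the effect of
one blow-up, we localize with respect to an auxiliary circle action on the
deformation to the normal cone, in the spirit of \cite{BFM75,DGMW,Th96}. The
resulting identity depends on an integer $k$, the order of vanishing along the
exceptional divisor, and is only valid for large $k$. Its terms are, however,
arithmetic polynomials in $k$ for large $k$. Averaging them in a suitable
sense eliminates $k$, removes the orbifold contributions created by the
blow-up, and produces both the logarithmic Todd class and the finite part.

Regularized generating series of cones are familiar as the coefficients of
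local Euler-Maclaurin formulas \cite{BV07,GPZ}. A different sum over blown-up
strata is due to Br\"uning, Kamber and Richardson \cite{BKR}. Theirs runs over
the strata of the orbit space and involves eta invariants.

\section{Statement of the result}\label{statement}

Identify $\g^*$ with $\g$ by an invariant inner product, and fix
$\mu\in\Lambda_+$. We begin with the shifting trick. Let $O=G.\mu$. For a
$G_\mu$-dominant weight $\lambda$, let $\Xi_\lambda\to O$ be the homogeneous
bundle whose fiber at $\mu$ is the irreducible $G_\mu$-module with highest
weight $\lambda$. The manifold $U=M\times O^-$ is prequantized by
$L_\mu=L\boxtimes\Xi_\mu^*$, and its reduced space at $0$ is $M_\mu$. By the
Borel-Weil-Bott Theorem,
\begin{equation}\label{shift}
N^{(m)}(\nu)=\RR\big(U,\,L_\mu^m\otimes\Xi^*_{\nu-m\mu}\big)^G
\qquad(\nu\in\Lambda_+),
\end{equation}
where the superscript denotes the multiplicity of the trivial representation.
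The norm square of the moment map of $U$ has finitely many critical values. We
denote the smallest nonzero one by $r_\mu^2$, with $r_\mu=\infty$ if there is
none.

The following definitions apply to any symplectic manifold $U$ with a
Hamiltonian $G$-action whose zero level $P=J^{-1}(0)$ is compact. We call such
a $U$ a \emph{Hamiltonian manifold}. Only its germ along $P$ will matter.

Choose an invariant compatible almost complex structure $I$. For $x\in P$, let
$H_x$ be the identity component of the stabilizer $G_x$, and let
$\m_x=\g_x^\perp$. There is an orthogonal decomposition
\begin{equation}\label{split}
T_xU=(\m_x.x\oplus I\m_x.x)\oplus B_x\oplus W_x
\end{equation}
into complex $G_x$-modules, such that $H_x$ acts trivially on $B_x$ and has no
nonzero fixed vector in $W_x$. By the local normal form theorem (see
\cite{SL91}), a neighborhood of the orbit of $x$ is modeled on
\begin{equation}\label{model}
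G\times_{G_x}(\m_x\times B_x\times W_x),\qquad
J[g,\alpha,u,v]=\mathrm{Ad}_g\big(\alpha+J_W(v)\big).
\end{equation}
Here $J_W:W_x\to\g_x$ is the quadratic moment map, so that
$\langle J_W(v),\xi\rangle$ is a fixed nonzero multiple of
$\langle i\xi v,v\rangle$.

Decompose $P/G$ according to the conjugacy class of $\g_x$, and call the
connected components of the pieces the \emph{strata}. There are finitely many.
A stratum $S$ is a symplectic orbifold $(S,\omega_S)$ with charts
$B_x/\pi_0(G_x)$, and its preimage $P_S\subset P$ is a manifold. An
equivariant vector bundle $E\to U$ gives orbifold bundles $A_l(E)\to S$, with
fibers
\begin{equation}
A_l(E)_x=(\Sym^lW_x^*\otimes E_x)^{H_x},\qquad l\ge0 .
\end{equation}
For trivial $E$, these are the graded pieces of the coordinate ring of the
cone $J_W^{-1}(0)/H_x$ normal to $S$.

As in \cite{K79,M96}, form the inertia orbifold
\[\Sigma_S=\{(x,\gamma)\,|\,x\in P_S,\ \gamma\in G_x/H_x\}/G.\]
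Let $d_\Sigma$ be the order of the generic isotropy group of each of its
components, and let $N_\Sigma$ be the normal bundle of the immersion
$\Sigma_S\to S$. With $F$ denoting curvature, put
\[\Ch^\Sigma(A)=\tr\big(\gamma\, e^{\frac i{2\pi}F(A)}\big),\qquad
D^\Sigma(N_\Sigma)=\det\big(1-\gamma^{-1}e^{-\frac i{2\pi}F(N_\Sigma)}\big).\]
If $S$ is compact, Kawasaki's Theorem \cite{K81} computes the index of its
Dirac operator with coefficients in an orbifold bundle $A$:
\begin{equation}\label{kawasaki}
\RR(S,A)=\int_{\Sigma_S}\frac1{d_\Sigma}\,
\frac{\Td(\Sigma_S)\,\Ch^\Sigma(A)}{D^\Sigma(N_\Sigma)}.
\end{equation}

For a noncompact stratum, the behavior of the characteristic forms at infinity
has to be specified. In Section \ref{blowup} we construct a compact symplectic
orbifold $\hat S$, a normal crossing divisor $Y=\bigcup Y_i\subset\hat S$, and
a diffeomorphism $\hat S\setminus Y\cong S$. The bundles $TS$ and $A_l(E)$
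extend to $\hat S$, and $\omega_S$ extends as a closed form. The closure of
$\Sigma_S$ in $\Sigma_{\hat S}$ is a union of components. We take all
connections to be smooth on $\hat S$, and define the \emph{logarithmic Todd
class} by
\begin{equation}
\Td^{\log}(\Sigma_S)=\Td(\Sigma_{\hat S})\prod_i\frac{1-e^{-y_i}}{y_i},
\qquad y_i=c_1(\cO(Y_i)).
\end{equation}
In the holomorphic case this is the Todd class of the bundle of vector fields
tangent to the divisor. Put
\begin{equation}\label{rrlog}
\RR^{\log}(S,A)=\int_{\Sigma_S}\frac1{d_\Sigma}\,
\frac{\Td^{\log}(\Sigma_S)\,\Ch^\Sigma(A)}{D^\Sigma(N_\Sigma)} .
\end{equation}
This integral converges absolutely. It equals (\ref{kawasaki}) if $S$ is
compact, since $Y$ is then empty. The \emph{contribution of $S$} is
\begin{equation}\label{tau}
\tau_S(E)=\fp\ \sum_{l=0}^\infty e^{-tl}\,\RR^{\log}\big(S,A_l(E)\big),
\end{equation}
where the finite part f.p.\ is the constant term of the Laurent expansion.

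The sum over $l$ can be carried out under the integral sign. Use invariant
connections on $W$ and $E$ for which the covariant derivatives along $\m_x$
agree with the Lie derivatives. These descend to $A_l(E)$. In an orbifold
chart their curvatures commute with $H_x$, and averaging over $H_x$ is the
projection onto $A_l(E)$. So if $g\in G_x$ represents $\gamma$, then for $t>0$
\begin{equation}\label{molien}
\sum_{l=0}^\infty e^{-tl}\,\Ch^\Sigma(A_l(E))=\int_{H_x}
\frac{\tr\big(gh\,e^{\frac i{2\pi}F(E)}\big)}
{\det\big(1-e^{-t}(gh)^{-1}e^{-\frac i{2\pi}F(W)}\big)}\,dh ,
\end{equation}
with $dh$ the normalized Haar measure. We write $\mathcal M_S(t)$ for this
Molien-Weyl integral when $E$ is the trivial line bundle.

Finally, $H_x$ acts trivially on a prequantum bundle at points of the zero
level. Hence $A_l(L_\mu^m\otimes E)=L_\mu^m\otimes A_l(E)$, and
$\Ch^\Sigma(L_\mu^m)=c_L^m\,e^{m\omega_S}$, where $c_L$ is the root of unity
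by which $\gamma$ acts on $L_\mu$.

\begin{theo}[Multiplicity Formula]\label{main}\mbox{}
\begin{enumerate}
\item[(a)] For every Hamiltonian manifold $U$, every stratum $S$ and every
$E$, the series in (\ref{tau}) converges for $t>0$ and extends meromorphically
to $t=0$. Its finite part $\tau_S(E)$ is a rational number. It depends only on
the germ along $P$ of the Hamiltonian action and of $E$, and not on any
auxiliary choice.
\item[(b)] For every $\mu\in\Lambda_+$ and every $m\ge1$,
\begin{equation}\label{new}
N^{(m)}(m\mu)=\sum_{S\subset M_\mu}\ \fp\int_{\Sigma_S}\frac1{d_\Sigma}\,
\frac{\Td^{\log}(\Sigma_S)\,\Ch^\Sigma(L_\mu^m)}{D^\Sigma(N_\Sigma)}\,
\mathcal M_S(t).
\end{equation}
\item[(c)] More generally, for every $\nu\in\Lambda_+$ with
$|\nu-m\mu|<m\,r_\mu$,
\begin{equation}\label{cone}
N^{(m)}(\nu)=\sum_{S\subset M_\mu}
\tau_S\big(L_\mu^m\otimes\Xi^*_{\nu-m\mu}\big).
\end{equation}
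\end{enumerate}
\end{theo}

The proof occupies Sections \ref{ktheory} to \ref{finite}.

\medskip\noindent{\bf Remarks.}
\begin{enumerate}
\item If $\mu$ is a regular value, the strata are compact, $W=0$ and
$\mathcal M_S(t)=1$. Then (\ref{new}) is exactly (\ref{old}).

\item Let $G=S^1$. A component $C$ of the fixed point set in the level set,
with normal bundle $\bigoplus N_j$ decomposed by weights, contributes
\[\fp\int_C\Td(C)\,e^{m\omega}\oint_{|z|=1}\frac{dz}{2\pi i z}\,
\prod_j\det\big(1-e^{-t}z^{-j}e^{-\frac i{2\pi}F(N_j)}\big)^{-1}.\]
The integral over the open stratum is normalized differently in \cite{DIR}, so
the two formulas need not agree term by term.

\item Recall that an \emph{arithmetic polynomial} is a finite sum
$\sum_\zeta\zeta^mp_\zeta(m)$, with roots of unity $\zeta$ and polynomials
$p_\zeta$. Each $\tau_S(L_\mu^m\otimes E)$ is an arithmetic polynomial in $m$.
A term $\zeta^mm^n$ can occur in it only if $\Sigma_S$ has a component of
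dimension at least $2n$ on which $c_L=\zeta$. This bounds the period of each
coefficient separately, as McMullen \cite{Mc78} did for rational polytopes.

\item One might hope for a formula in which the open stratum contributes the
integral of the Todd form of the reduced metric. We show in Section
\ref{metric} that this integral depends on $I$. Some normalization at the ends
of the strata is therefore necessary if the terms are to be symplectic
invariants.
\end{enumerate}

\noindent{\bf Example.} Let $G=SU(2)$ act on $M=\C P(1)^4$, with
$L=\cO(1,1,1,1)$ and $\mu=0$. We compute the multiplicity $n(m,j)$ of the
representation of integer spin $j$ in $\RR(M,L^m)$. The condition in (c) reads
$j<m$.

The reduced space is a sphere of area $1$. It has three singular points, the
collinear configurations. At each of them $H_x$ is a maximal torus, acting on
$W_x=\C^2$ by the two roots. Such a point contributes
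\[\fp\sum_{w=-j}^j\frac{e^{-|w|t}}{1-e^{-2t}}
=\sum_{w=-j}^j\frac{1-|w|}2=\frac{2j+1}2-\frac{j(j+1)}2 .\]
The open stratum has Euler number $-1$, so its logarithmic Todd class
integrates to $-\frac12$. Its stabilizer $\{\pm1\}$ acts trivially on the
coefficient bundle, and $\Xi_\nu^*$ has trivial determinant. This stratum
therefore contributes $(2j+1)(m-\frac12)$. Altogether,
\[n(m,j)=(2j+1)(m+1)-\tfrac32\,j(j+1)\qquad(j<m).\]
This agrees with the Clebsch-Gordan value
$\binom{2m-j+2}2-4\binom{m-j+1}2$. For $m\le j\le2m$ the true value is
$\binom{2m-j+2}2$, which differs from our expression once $j\ge m+2$. Thus the
radius $r_\mu$ cannot be enlarged in general. The term quadratic in $j$ comes
from the singular points alone. On Kirwan's desingularization, an orbifold
surface, the Riemann-Roch number of the same bundle grows only linearly in $j$.

\section{Some equivariant $K$-theory}\label{ktheory}

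We use the index of transversally elliptic symbols \cite{A74}, with the sign
conventions of \cite{P01,PV19}. Let a compact Lie group $\Gamma$ act on a
manifold $X$, preserving an almost Hermitian structure, and let $c$ denote
Clifford multiplication on $\bigwedge_\C TX$. An equivariant map $\phi$ from
$X$ to the Lie algebra defines the vector field
$\kappa_\phi(x)=\phi(x)_X(x)$, where $\xi_X$ generates the flow $\exp(-t\xi)$.
It also defines the symbol
\[(x,\zeta)\mapsto c\big(\zeta-\kappa_\phi(x)\big)\otimes1_E,
\qquad\zeta\in T_xX.\]
For $\zeta$ orthogonal to the orbit, this is invertible unless $\zeta=0$ and
$\kappa_\phi(x)=0$. If the zero set of $\kappa_\phi$ is compact, the symbol is
therefore transversally elliptic. Its index $\RR(X,E,\phi)$ is a virtual
representation of $\Gamma$ with finite multiplicities. It is a sum of
contributions from the isolated parts of the zero set, each depending only on
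a neighborhood of that part. It is unchanged by homotopies during which the
zeros stay in a compact set.

Let $U$ be a Hamiltonian manifold. The zeros of $\kappa_J$ are the critical
points of $|J|^2$. In the model (\ref{model}), the dilation
$(\alpha,v)\mapsto(s^2\alpha,sv)$ multiplies $|J|^2$ by $s^4$. So $P$ has an
invariant neighborhood $U'$ containing no other critical points, and we may
define
\begin{equation}
q(U,E)=\RR(U',E,J)^G .
\end{equation}

\begin{theo}[P.-E. Paradan \cite{P01}, see also \cite{PV19}]\label{paradan}
Let $U$ be compact. Suppose that at every critical point $x$ of $|J|^2$ with
$\beta=J(x)\ne0$, all weights of $\beta$ on $E_x$ are strictly positive. Then
$\RR(U,E)^G=q(U,E)$.
\end{theo}

No regularity of the zero level is assumed here. We need two more facts about
these indices. Both are variants of computations in \cite[Sections 5 and
6]{P01}, and we give the reductions to the model symbols treated there.

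\begin{lemma}\label{fixed}
Let $G\times S^1$ act on a symplectic manifold $X$ with moment map
$\phi=(J,h)$, where $h>0$. Let $C$ be a $G$-invariant union of components of
the fixed point set of $S^1$, such that $C\cap J^{-1}(0)$ is compact and
isolated in the zero set of $\kappa_\phi$. Split the normal bundle of $C$ as
$N^+\oplus N^-$, according to the sign of the Hessian of $h$. Suppose that
$N^-$ has constant rank $n$, and that $S^1$ acts with weights $\pm1$ on the
normal bundle and trivially on $E|C$. Then $C\cap J^{-1}(0)$ contributes
\[(-1)^n\sum_{i,j\ge0}z^{i+j+n}\,
q\big(C,\,E\otimes\Sym^i(N^+)^*\otimes\Sym^jN^-\otimes\det N^-\big)\]
to the $G$-invariant part of $\RR(X,E,\phi)$, where $z$ is the standard
character of $S^1$.
\end{lemma}

\begin{proof}
Identify a neighborhood of $C$ with the normal bundle, and split its tangent
bundle by an invariant connection. After a homotopy, the almost Hermitian
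structure and $E$ are pulled back from $C$. Let $\beta$ be the vector field of
the circle action; it is vertical. Let $\kappa'$ be the sum of $\beta$ and the
horizontal lift of $\kappa_J|C$.

The vertical part of $\kappa_\phi$ at a normal vector $v$ is
$h\beta+O(|J|\,|v|)$. Near $C\cap J^{-1}(0)$, every convex combination of
$\kappa_\phi$ and $\kappa'$ therefore has positive inner product with $\beta$,
unless $v=0$. On $C$ the two fields agree. So we may replace $\kappa_\phi$ by
$\kappa'$, through transversally elliptic symbols.

The symbol is now the product of the deformed symbol of $C$ and the fiberwise
symbol $c(\zeta-\beta)$. The index of the latter is the inverse of
$\sum(-1)^i\bigwedge^i(N^+\oplus N^-)^*$, expanded in nonnegative powers of
$z$ (\cite{A74}, \cite[Section 5]{P01}). Since $(N^+)^*$ and $N^-$ have weight
one, the multiplicative property of the index gives the formula.
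\end{proof}

\begin{lemma}\label{constant}
If $U$ has a single stratum $S$ and $W=0$, then $q(U,E)=\RR(S,A_0(E))$.
\end{lemma}

\begin{proof}
By (\ref{split}) and (\ref{model}), a neighborhood of $P$ can be identified
with a neighborhood of the zero section in the bundle
$\mathfrak M=\bigcup_x\m_x$, with $J(x,\alpha)=\alpha+O(|\alpha|^2)$. Choose
$I$ so that $\m_x\to T_xU$ is isometric for $x\in P$. Identify $TU$ with the
pullback of $B\oplus\mathfrak M\oplus\mathfrak M$, the last two summands being
the orbit and fiber directions, and write $\zeta=(\zeta_1,\zeta_2,\zeta_3)$.
Then $\kappa_J=(0,\alpha,0)+e$ with $e=O(|\alpha|^2)$. Consider the symbols
\[c\big((\zeta_1,\,s\zeta_2-\alpha,\,\zeta_3)-se\big),\qquad0\le s\le1.\]
If $\zeta$ is orthogonal to the orbit, then $\zeta_2=O(|\alpha||\zeta|)$. If
the argument of $c$ also vanishes, it follows that $\zeta=O(|\alpha|^2)$. For
small $\alpha$ this forces $\alpha=0$ and $\zeta=0$. So the symbols remain
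transversally elliptic.

At $s=0$ we have the product of the symbol $c(\zeta_1)$ on $P$ and the
fiberwise symbol $c(-\alpha,\zeta_3)$. As in the case of a regular value
\cite[Section 6]{P01}, the second factor is the Bott symbol, and it does not
change the index \cite{A74}. The first factor is the symbol of the horizontal
Dirac operator on $P$. Invariant sections take values in the $H_x$-fixed
subspaces, and on such sections this operator is a Dirac operator of $S$ with
coefficients in $A_0(E)$.
\end{proof}

\section{Blowing up the strata}\label{blowup}

The construction in this section is that of Meinrenken and Sjamaar
\cite{MS99}. We arrange it so that the blow-down map respects the zero level,
and we keep track of the exceptional divisors.

Let $S$ be a closed stratum. Let $Z$ be the image of a small disc bundle in
$\bigcup_{x\in P_S}\m_x$ under the map
$(x,\alpha)\mapsto\exp_x(I\alpha_U(x))$. By (\ref{split}), $Z$ is an invariant
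symplectic submanifold with $Z\cap P=P_S$. It satisfies the hypothesis of
Lemma \ref{constant}, and its symplectic normal bundle $N$ restricts to $W$ on
$P_S$.

The metric induces a compatible Hermitian structure and an invariant Hermitian
connection $\nabla$ on $N$. Let $\Psi(\xi)=\mathcal L_\xi-\nabla_{\xi_Z}$ be
its moment. Let $\theta$ be the equivariant $\g$-valued $1$-form on $P_S$
given by orthogonal projection to $\m_x.x\cong\m_x$, and pull it back to $Z$.
Replacing $\nabla$ by $\nabla+\Psi(\theta)$, we achieve that
\begin{equation}\label{moment}
\Psi(\xi)_x=0\qquad\mbox{for }x\in P_S,\ \xi\in\m_x .
\end{equation}
The normal exponential map and Moser's method identify a neighborhood of $Z$
with a neighborhood of the zero section of $N$, carrying the minimal coupling
form of $\nabla$. These data are determined by $I$ and depend smoothly on it.

In this model, multiplication by scalars of modulus one is a circle action
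commuting with $G$, with Hamiltonian $\rho=\pi|v|^2$. Moreover
$J(p,v)=J(p)+J_N(p,v)$ for $p\in Z$ and $v\in N_p$, where
$\langle J_N,\xi\rangle$ is a fixed multiple of $\langle i\Psi(\xi)v,v\rangle$.
For $p=(x,\alpha)$, the $\m_x$-component of $J(p)$ has norm at least a
constant times $|\alpha|$. By (\ref{moment}), that of $J_N(p,v)$ is
$O(|\alpha||v|^2)$. Near $P_S$ the zero level is therefore a bundle of cones:
\begin{equation}\label{cones}
P=\{(x,v)\,|\,x\in P_S,\ v\in W_x,\ J_W(v)=0\}.
\end{equation}

Shrink $Z$, and choose $a>0$ so small that the model and (\ref{cones}) are
valid on the compact tube $\{\rho\le2a\}$ over $\overline Z$. Delete from $U$
the part of this tube that lies over $\partial Z$; it does not meet $P$. Now
let $\tilde U$ be the symplectic cut \cite{L95} obtained by removing
$\{\rho<a\}$ and dividing $\{\rho=a\}$ by the free circle action. It is a
Hamiltonian manifold, with zero level $\tilde P$ and exceptional divisor
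$Y=\mathbb P(N)$. The equivariant line bundle $\cO(Y)$ has an invariant section
vanishing transversally along $Y$, and it restricts to the tautological bundle
on $Y$. (If $N=0$, then $\tilde U=U\setminus Z$ and $Y$ is empty.)

Fix a nondecreasing function $f$ on $[1,\infty)$, smooth on $(1,\infty)$, with
$f(s)=\sqrt{1-1/s}$ near $s=1$ and $f(s)=1$ for $s\ge\frac32$. The formula
$b(p,v)=(p,f(\rho/a)v)$ defines a smooth equivariant blow-down map
$b:\tilde U\to U$. We denote $b^*E$ again by $E$.

\begin{lemma}\label{properties}\mbox{}
\begin{enumerate}
\item[(a)] Let $(x,v)\in P$ with $v\ne0$. If $\xi\in\g$ is tangent at $(x,v)$
to the scalar circle orbit, then $\xi$ fixes $(x,v)$. Hence a point of
$\tilde P$ has the same stabilizer algebra as its representatives in $P$, and
this algebra acts trivially on the fiber of $\cO(Y)$.
\item[(b)] The map $b$ sends $\tilde P$ to $P$. The strata of $\tilde U$ are
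the cuts $\tilde S'$ of the strata $S'\ne S$, and $b$ induces diffeomorphisms
$\tilde S'\setminus Y\cong S'$. The divisor $Y$ is transverse to
$P_{\tilde S'}$, and $b:P_{\tilde S'}\cap Y\to P_S$ is a submersion.
\end{enumerate}
\end{lemma}

\begin{proof}
In (a) we have $\xi\in\g_x$ and $\xi v=i\lambda v$ for some real $\lambda$.
Then $\langle J_W(v),\xi\rangle=0$ gives $\lambda=0$.

By (\ref{cones}), the part of $P_{S'}$ in the tube is cut out by a locally
trivial bundle over $P_S$, whose fibers are $\C^*$-invariant submanifolds of
$W_x\setminus0$. Near $Y$, its cut is a neighborhood of the zero section in
the tautological line bundle over the projectivization of this bundle.
Together with (a), this gives (b).
\end{proof}

On $\tilde U\setminus Y$, the map $b$ is isotopic to the symplectic inclusion
into $U$, through radial maps that preserve the strata. So the diffeomorphisms
in (b) identify the complex bundles $TS'$, $W$ and $A_l(E)$ with their
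counterparts for $\tilde U$.

Now number the strata $S_1,\dots,S_r$ so that the dimension of the stabilizer
does not increase. Put $U_0=U$. The transform $\hat S_j$ of $S_j$ in $U_{j-1}$
has stabilizers of maximal dimension, so it is closed. Let $U_j$ be the
blow-up of $U_{j-1}$ along it, with exceptional divisor $Y_j$. The zero level
of $U_r$ is empty. We pull back $\cO(Y_i)$ and its section $\sigma_i$ to all
later stages, and continue to write $Y_i$ for the zero set. By Lemma
\ref{properties}, the stabilizer algebras at points of the zero level act
trivially on these bundles. Hence they descend to the strata.

On every stratum of $U_j$, the sections $\sigma_1,\dots,\sigma_j$ have normal
crossings: the differentials of those that vanish at a given point are jointly
surjective. This follows by induction from Lemma \ref{properties}(b). Away
from $Y_j$, the map $b$ is a diffeomorphism of strata. On the intersection of
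a stratum with $Y_j$ it is a submersion, and that intersection is transverse.

The compact orbifold $\hat S_j$, with the divisors $Y_1,\dots,Y_{j-1}$, is the
compactification used in Section \ref{statement}. The bundles $W$ and $A_l(E)$
on it are those of the Hamiltonian manifold $U_{j-1}$. The pullback of
$\omega$ under the composite blow-down is basic on $P_{\hat S_j}$, and it
extends $\omega_{S_j}$.

Consider a component of $\Sigma_{\hat S_j}$. If $\gamma$ acts nontrivially on
$\cO(Y_i)$, the invariant section $\sigma_i$ vanishes on the whole component.
If $\gamma$ acts trivially, then $d\sigma_i$ is $\gamma$-invariant at the
zeros of $\sigma_i$, so $\sigma_i$ remains transversal on the component. We
conclude:
\begin{equation}\label{sectors}
\begin{array}{c}
\mbox{the closure of $\Sigma_{S_j}$ consists of those components of
$\Sigma_{\hat S_j}$}\\
\mbox{on which $\gamma$ acts trivially on all $\cO(Y_i)$.}
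\end{array}
\end{equation}
In particular, (\ref{rrlog}) is a characteristic number of a compact orbifold.

\begin{prop}\label{invariance}
The numbers $\RR^{\log}(S,A_l(E))$ do not depend on the choices made in this
construction.
\end{prop}

\begin{proof}
We use a deformation argument, as in \cite{MS99}. Consider a smooth family of
Hamiltonian manifolds over $[0,1]$, whose total space $\mathcal U$ has compact
zero level. Call it admissible if, for each point $x$ of the zero level, the
$\g_x$-component of $J$ vanishes near $x$ on the fixed point set
$\mathcal U^{H_x}$.

This fixed point set maps submersively to $[0,1]$. In an admissible family,
$J$ maps it near $x$ to $\m_x^{H_x}$, and by (\ref{model}) it does so
submersively on each fiber. Hence the points of the zero level with stabilizer
algebra in a given conjugacy class form a submanifold of $\mathcal U$ that
maps submersively to $[0,1]$. The strata with stabilizers of maximal dimension
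thus move in smooth proper families. Such a family can be blown up fiberwise,
using smoothly varying $I$, $Z$ and $a$.

The new family is again admissible. This is clear away from $Y$. At a point
$x\in Y$ of the zero level, $H_x$ acts trivially on the normal line of $Y$, by
Lemma \ref{properties}(a). So the fixed points of $H_x$ outside $Y$ are dense
among those near $x$. Up to the circle action, they are fixed points in the
old family near a representative of $x$, and the condition holds there.

Suppose now that two sequences of choices are given, for the same numbering of
the strata. Start with the constant family. At each step, join the two almost
complex structures by interpolating their metrics. We take all families to be
constant near the ends of the interval, which leaves room to shrink $Z$ and
$a$ before $I$ starts to move. In this way we obtain smooth families of
compact symplectic orbifolds $\hat S_j$, with bundles $A_l(E)$ and $\cO(Y_i)$.
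By (\ref{sectors}), the numbers (\ref{rrlog}) are constant along them.

Two numberings differ by exchanges of consecutive strata with stabilizers of
equal dimension. The transforms of two such strata are closed and disjoint. We
may choose disjoint tubes around them, and then the two blow-ups commute.
\end{proof}

\section{Taking finite parts}\label{finite}

We first determine how $q$ changes when one stratum is removed.

\begin{prop}\label{step}
Let $\tilde U$ be the blow-up of $U$ along a closed stratum $S$. For every $E$
and all sufficiently large $k$,
\begin{equation}\label{stepformula}
q(U,E)=q\big(\tilde U,E\otimes\cO(-kY)\big)+\sum_{l=0}^{k-1}\RR(S,A_l(E)).
\end{equation}
\end{prop}

\begin{proof}
If $N=0$, this follows at once from Lemma \ref{constant}, so assume $N\neq 0$.
Give $\C P(1)$ the area $3a$. Let $u:\C P(1)\to[0,3a]$ generate the rotations,
with $u=\pi|w|^2$ in a Darboux coordinate $w$ centered at its minimum. Let $X$
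be the symplectic cut of $U\times\C P(1)$ obtained by removing $\{\rho+u<a\}$
and dividing $\{\rho+u=a\}$ by the diagonal circle action. This is the blow-up
along $Z\times\{0\}$.

The group $G\times S^1$ acts on $X$, where $S^1$ rotates the sphere, with
moment map $(J,h)$ and $h=4a-u>0$. The set $Q=J^{-1}(0)\subset X$ is compact.
We pull back $E$ by the $S^1$-invariant map $X\to U$ which is given on the
tube by $(p,v,w)\mapsto(p,f((\rho+u)/a)v)$.

The fixed point set of $S^1$ has three parts. Their normal bundles have
weights $\pm1$, and as $G$-bundles they are as follows:
\[\begin{array}{l|c|c}
C&N^+&N^-\\ \hline
\{u=3a\}\cong U&\C&0\\
\{v=0,\ u=a\}/S^1\cong Z&N&\C\\
\{u=0\}\cong\tilde U&0&\cO(-Y)
\end{array}\]
For the second line, note that $h=3a+\rho-(\rho+u-a)$, and that $\rho+u-a$ is
the Hamiltonian for rotation in the normal line of the exceptional divisor of
$X$. For the third line, note that $\tilde U$ is the proper transform of
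$U\times\{0\}$, which has trivial normal bundle. In all three cases $\g_y$
acts trivially on $N^-_y$ for $y\in C\cap Q$; in the third case this is Lemma
\ref{properties}(a).

Put $\phi_s=(J,sh)$ for $0\le s\le1$. We claim that in a fixed neighborhood of
$Q$, the zeros of $\kappa_{\phi_s}$ for $s>0$ are exactly the $S^1$-fixed
points in $Q$. It suffices to check this near each $y\in Q$.

Suppose first that $y$ is not fixed by $S^1$. Then its stabilizer algebra in
$\g\oplus\R$ is contained in $\g$. This is clear away from the exceptional
divisor. On the exceptional divisor we have $y=[x,v,w]$ with $v\ne0$ and
$w\ne0$. If $(\xi,\lambda)$ fixes $y$, then $\xi$ moves $(x,v)$ along the
scalar circle orbit with speed $\pm\lambda$, so $\lambda=0$ by Lemma
\ref{properties}(a). By the slice theorem, the stabilizer algebras of nearby
points are also contained in $\g$. Since $sh\ne0$, the field
$\kappa_{\phi_s}$ has no zeros near $y$.

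Suppose next that $y$ is fixed by $S^1$, and use the local normal form for
$G\times S^1$ at $y$. The symplectic slice is $N^0\oplus N^+_y\oplus N^-_y$,
where $S^1$ fixes $N^0$. The function $h-h(y)$ is a positive quadratic form on
$N_y^+$ plus a negative one on $N_y^-$. The map $J$ does not depend on the
$N^-_y$-coordinate. Let $R$ generate the dilations with weight $2$ on $\m_y$,
weight $1$ on $N^0\oplus N_y^+$, and weight $0$ on $N_y^-$. Then
$R|J|^2=4|J|^2$ and $Rh\ge0$. At a zero of $\kappa_{\phi_s}$ we have
\[\tfrac12\,d|J|^2+sh\,dh=0 .\]
Evaluating on $R$ gives $J=0$, and then the equation gives $dh=0$. This proves
the claim.

For $s=0$ the zero set near $Q$ is $Q$ itself. So, on a small invariant
neighborhood of $Q$, the indices for $\phi_0$ and $\phi_1$ are equal. The
symbol for $\phi_0$ is transversally elliptic for $G$ alone. The $G$-invariant
part of its index is therefore finite dimensional, that is, a Laurent
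polynomial in $z$. By Lemma \ref{fixed}, the $G$-invariant part of the index
for $\phi_1$ is
\[\sum_{k\ge0}z^k\,q(U,E)
-\sum_{l\ge0,\ j\ge1}z^{l+j}\,q(Z,E\otimes\Sym^lN^*)
-\sum_{k\ge1}z^k\,q\big(\tilde U,E\otimes\cO(-kY)\big).\]
The coefficient of $z^k$ must vanish for large $k$. Since
$q(Z,E\otimes\Sym^lN^*)=\RR(S,A_l(E))$ by Lemma \ref{constant}, this is
(\ref{stepformula}).
\end{proof}

Let $s(k)$ be a sequence that agrees for large $k$ with an arithmetic
polynomial $\sum_\zeta\zeta^kp_\zeta(k)$. The $p_\zeta$ are uniquely
determined, and we define the \emph{mean} of $s$ by
\[\langle s\rangle=\int_0^1p_1(k)\,dk .\]
The polynomial $p_1$ is the average of the polynomials that represent $s$ on
the residue classes modulo a period. So $\langle s\rangle$ is rational if $s$
takes rational values.

\begin{lemma}\label{mean}
Let $s(k)=\sum_{0\le l<k}a_l$. Then $s(k)$ is an arithmetic polynomial for
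large $k$ if and only if $a_l$ is one for large $l$. In that case
$\sum a_le^{-tl}$ converges for $t>0$, extends meromorphically to $t=0$, and
has finite part $\langle s\rangle$.
\end{lemma}

\begin{proof}
Only the value of the finite part needs proof. Summation by parts gives
\[\sum_{l\ge0}a_le^{-tl}=(e^t-1)\sum_{k\ge1}s(k)e^{-tk}.\]
The right hand side is linear in $s$. If $s$ has finite support, or if
$s(k)=\zeta^kk^n$ with $\zeta\ne1$, the last sum is regular at $t=0$, and the
finite part is zero. If $s(k)=k^n$, the last sum is $n!\,t^{-n-1}$ plus a
regular function. The finite part is then $n!/(n+1)!=\int_0^1k^n\,dk$.
\end{proof}

\begin{theo}\label{local}
For every Hamiltonian manifold $U$ and every $E$, the numbers
$\RR^{\log}(S,A_l(E))$ are arithmetic polynomials in $l$ for large $l$, and
\[q(U,E)=\sum_S\tau_S(E).\]
\end{theo}

\begin{proof}
We use induction on the number $r$ of strata. For $r=0$ both sides vanish. For
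$r>0$, the Theorem holds for $\tilde U=U_1$ and all bundles on it. The strata
$\tilde S_2,\dots,\tilde S_r$ of $\tilde U$ have the same compactifications
$\hat S_j$ as $S_2,\dots,S_r$. The only difference is that $Y_1$ is not
counted as part of their boundary.

Let $j\ge2$. Since the stabilizer algebras act trivially on $\cO(Y_1)$, we
have $A_l(E\otimes\cO(-kY_1))=A_l(E)\otimes\cO(-kY_1)$ on $\hat S_j$. Consider
a component of the inertia orbifold on which $\gamma$ acts on $\cO(-Y_1)$ by
$\zeta$. On it, the twist multiplies the integrand in (\ref{rrlog}) by
$\zeta^ke^{-ky_1}$. Hence, for all $k\in\Z$,
\begin{equation}\label{expand}
\RR^{\log}\big(\tilde S_j,A_l(E\otimes\cO(-kY_1))\big)
=\sum_{\zeta,n}\zeta^kk^n\,c_{j,\zeta,n}(l),
\end{equation}
where the finite range of summation does not depend on $l$. The functions
$k\mapsto\zeta^kk^n$ are linearly independent. So each $c_{j,\zeta,n}(l)$ is a
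linear combination, with coefficients independent of $l$, of the left hand
sides for finitely many $k$. By induction, it is an arithmetic polynomial for
large $l$.

The mean of $\zeta^ke^{-ky_1}$ with respect to $k$ is $(1-e^{-y_1})/y_1$ if
$\zeta=1$, and zero otherwise. By (\ref{sectors}), the mean of (\ref{expand})
is therefore
\begin{equation}\label{average}
\RR^{\log}(S_j,A_l(E))=\sum_n\frac{c_{j,1,n}(l)}{n+1}.
\end{equation}
This proves the first assertion for $j\ge2$. The induction hypothesis also
gives
\[q\big(\tilde U,E\otimes\cO(-kY_1)\big)
=\sum_{j\ge2}\sum_{\zeta,n}\zeta^kk^n\ \fp\sum_le^{-tl}c_{j,\zeta,n}(l).\]
This is an arithmetic polynomial in $k$, and by (\ref{average}) its mean is
$\sum_{j\ge2}\tau_{S_j}(E)$.

It now follows from (\ref{stepformula}) that $\sum_{l<k}\RR(S_1,A_l(E))$ is an
arithmetic polynomial for large $k$. By Lemma \ref{mean}, the first assertion
holds for $S_1$, and the mean of this sum is $\tau_{S_1}(E)$. Taking the mean
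of both sides of (\ref{stepformula}) completes the induction.
\end{proof}

\begin{proof}[Proof of Theorem \ref{main}]
The finite parts exist by Theorem \ref{local} and Lemma \ref{mean}. They are
independent of choices by Proposition \ref{invariance}. As in (\ref{average}),
the number $\RR^{\log}(S,A)$ is obtained from the integers
$\RR(\hat S,A\otimes\cO(-\sum k_iY_i))$ by taking the mean in each $k_i$. It
is therefore rational, and so is $\tau_S(E)$, by Lemma \ref{mean}. This proves
(a).

For (c), let $U=M\times O^-$ and $\lambda=\nu-m\mu$. Consider a critical point
of $|J|^2$ on $U$ with moment $\beta\ne0$, so that $|\beta|\ge r_\mu$. The
weight of $\beta$ on $L_\mu^m$ is $m|\beta|^2$. Its weights on $\Xi_\lambda^*$
have absolute value at most $|\lambda||\beta|<m|\beta|^2$. So Theorem
\ref{paradan} applies to $L_\mu^m\otimes\Xi_\lambda^*$. Together with
(\ref{shift}) and Theorem \ref{local}, it gives (\ref{cone}). Part (b) is the
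case $\nu=m\mu$, written out by means of (\ref{molien}).
\end{proof}

\section{The Todd form of the reduced metric}\label{metric}

An invariant compatible almost complex structure $I$ induces an almost
K\"ahler structure on each stratum. Let $\nabla^I$ be its canonical Hermitian
connection, that is, the complex linear part of the Levi-Civita connection. On
a compact stratum the Todd form of $\nabla^I$ represents the Todd class. On a
noncompact stratum its integral need not be an invariant.

Let $M=C\times\C P(1)^4$, where $C$ is a flat $2$-torus with complex
coordinate $w$. Let $S^1$ rotate the four spheres simultaneously. Normalize
$J$ so that the six fixed tori with normal weights $(1,1,-1,-1)$ lie in the
zero level. The action is free away from the fixed points, so the open stratum
$S$ of $M_0$ is an $8$-manifold.

\begin{prop}\label{anomaly}
There is a smooth family $I_\epsilon$ of invariant compatible almost complex
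structures on $M$ such that $\int_S\Td(\nabla^{I_\epsilon})\,e^{m\omega_S}$
converges absolutely, and such that the constant term of this polynomial in
$m$ depends on $\epsilon$.
\end{prop}

Consequently, no formula valid for all $I$ and $m$ expresses $N^{(m)}(0)$ as
this integral plus terms that are independent of $I$.

\begin{proof}
Near each of the six tori, choose an equivariant Darboux chart in
$C\times\C^2\times\C^2$, with coordinates $(w,x,y)$, in which the action is
generated by $\xi=(0,ix,-iy)$. Let $I_0$, with metric $g_0$, be standard in
these charts, and put $r^2=|x|^2+|y|^2$. In one of the charts consider the
invariant symmetric tensor
\[k=\mathrm{Re}\big(dw\cdot(x_1\,dy_1-y_1\,dx_1)\big)=g_0(K\,\cdot\,,\cdot).\]
The endomorphism $K$ is symmetric and anticommutes with $I_0$. Let $\chi$ be
an invariant cutoff function, equal to $1$ near the torus. Then
$I_\epsilon=I_0\,e^{\epsilon\chi K}$ is compatible with $\omega$, and its
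metric is $g_\epsilon=g_0+\epsilon k+O(r^2)$.

Using polar coordinates in $(x,y)$, compactify $P_S$ to a manifold with
boundary. Each boundary component is $C\times S^3\times S^3$, and the circle
still acts freely. The pullback of $TS$ to $P_S$ is the orthogonal complement
$\mathcal H$ of $\xi$ and $I_\epsilon\xi$ in $TM$. By the formulas of Gauss
and O'Neill, the pullback of $\nabla^{I_\epsilon}$ is
\[\nabla^{\mathcal H}+\theta_\epsilon\Psi,\qquad
\theta_\epsilon=\frac{g_\epsilon(\xi,\cdot)}{g_\epsilon(\xi,\xi)},\qquad
\Psi=\mathcal L_\xi-\nabla^{\mathcal H}_\xi ,\]
where $\nabla^{\mathcal H}$ is the projection of the canonical Hermitian
connection of $M$. Since $\xi/r$ extends to the boundary without zeros,
$\mathcal H$, $\nabla^{\mathcal H}$ and $\Psi$ extend smoothly. Since
$k(\xi,\cdot)=\mathrm{Im}(x_1y_1\,dw)$, the form $\theta_\epsilon$ also
extends smoothly. On the boundary component in the chosen chart it restricts to
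\[\theta_0+2\pi\epsilon\,\eta,\qquad
\eta=\frac1{2\pi}\mathrm{Im}(\varphi\,dw),\qquad\varphi=x_1y_1/r^2 .\]
This proves the absolute convergence.

Along $C$, the Christoffel symbols of $g_\epsilon$ are the real part of a
complex trilinear form. They are therefore antilinear as endomorphisms, and
the Hermitian connection on $TM|C$ does not depend on $\epsilon$. It follows
that the restrictions of $\mathcal H$, $\nabla^{\mathcal H}$ and $\Psi$ to the
boundary do not depend on $\epsilon$. There we have
\[\mathcal H=TC\oplus\C(x,y)\oplus x^\perp\oplus y^\perp,\qquad
i\Psi=\mathrm{diag}(0,0,1,-1).\]
Let $\Omega$ be $\frac i{2\pi}$ times the curvature on the boundary for
$\epsilon=0$. Let $\Td_4$ be the Todd polynomial of degree four, and write
\[p(s)=\Td_4(\Omega+s\,i\Psi)=\sum_jp_js^j .\]
The curvature for general $\epsilon$, normalized in the same way, is
$\Omega+\epsilon\,d\eta\;i\Psi$ modulo multiples of $\eta$. The Chern-Weil
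variation formula and Stokes' Theorem give
\[\frac d{d\epsilon}\int_S\Td(\nabla^{I_\epsilon})
=\int_{\partial}\eta\wedge p'(\epsilon\,d\eta),\qquad
\partial=C\times(S^3\times S^3)/S^1 .\]
The right hand side is a polynomial in $\epsilon$, with linear coefficient
$2\int_\partial p_2\wedge\eta\wedge d\eta$. We show that this is not zero.

For $\epsilon=0$, the reduced metric near the torus is the product of $C$ and
a K\"ahler cone. The transverse K\"ahler manifold of the cone is a product of
two spheres of curvature $8$. Let $h_1,h_2$ be their area forms, normalized to
total area $1$. The curvature of a K\"ahler cone vanishes on the radial complex
line. On the orthogonal complement, it is the transverse curvature minus the
tensor of constant holomorphic sectional curvature $4$. So the only nonzero
block of $\Omega$ is the one for $x^\perp\oplus y^\perp$, and its entries
satisfy
\[\Omega_{11}=h_1-\tfrac12h_2,\qquad\Omega_{22}=h_2-\tfrac12h_1,\qquad
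\Omega_{12}\Omega_{21}=-\tfrac14h_1h_2 .\]
The Chern forms of $\Omega+s\,i\Psi$ are therefore
\[c_1=\tfrac12(h_1+h_2),\qquad
c_2=\tfrac32h_1h_2+\tfrac32(h_2-h_1)s-s^2,\qquad c_3=c_4=0 .\]
From $720\,\Td_4=-c_1^4+4c_1^2c_2+3c_2^2+c_1c_3-c_4$ we get
$720\,p_2=-\frac{49}2h_1h_2$.

On the other hand, $\eta\wedge d\eta$ is a nonzero constant times
$|\varphi|^2\,d\arg\varphi$, wedged with the area form of $C$. Where
$\varphi\ne0$, its argument winds once around each fiber of
$\partial\to C\times\C P(1)^2$. Hence
$\int_\partial p_2\wedge\eta\wedge d\eta\ne0$.
\end{proof}

\end{document}
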